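\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\zz}{\mathbf Z}
\newcommand{\pp}{\mathbf P^1}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\pd}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dist}{\operatorname{dist}}

\title[Hulls at a maximum complex tangent]{Bishop's dichotomy and local hulls at a CR singular point of maximum complex tangent space}
\author{Claude}
\date{Autonomous unpublished manuscript}

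\begin{document}

\begin{abstract}
We study the local hull of a real analytic $2p$-dimensional submanifold of $\cc^{2p}$ at a complex tangent of dimension $p$, when the quadratic part is a product of quadrics of elliptic, hyperbolic and complex type. We show that Bishop's dichotomy extends to these singularities, and that the dividing line is the transcendental curve $|\Log(-\mu)|=\pi$, where $\mu$ runs over the eigenvalues of the Moser--Webster map. If one eigenvalue lies beyond this curve, analytic discs are attached to the submanifold at all small scales. If all eigenvalues lie inside it, the submanifold is locally polynomially convex, provided that it has the maximum number of deck transformations or that $p=2$. Thus the singularities of complex type, introduced by Gong and Stolovitch, fall into two open classes with opposite behavior. We also compute the local hull, in terms of the Weierstrass function, at abelian singularities without hyperbolic component. Finally, we show that in $\cc^4$ a generic perturbation of a quadric of complex type beyond the curve has a hull of holomorphy with interior points.
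\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
A real $n$-dimensional submanifold $M$ of $\cc^n$ is locally polynomially convex wherever it is totally real, so its local hull is of interest only at complex tangents. When the complex tangent space is a line, the hull is governed by the Bishop invariant $\gamma$. At an elliptic point, $\gamma<1/2$, Bishop~\cite{Bi65} found small analytic discs attached to $M$. The hull that they fill was determined by Kenig--Webster~\cite{KW82,KW84}, Moser--Webster~\cite{MW83}, Huang--Krantz~\cite{HK95} and Huang~\cite{Hu98}. At a hyperbolic point, $\gamma>1/2$, a surface in $\cc^2$ is locally polynomially convex by a theorem of Forstneri\v c and Stout~\cite{FS91}; see Alagandala~\cite{Al25} for results with $n>2$. At a parabolic point the answer depends on higher order terms~\cite{Wi95,Jo97}.

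Gong and Stolovitch~\cite{GS14,GS16,GS19} extended the Moser--Webster theory to complex tangents of the largest possible dimension, $p=n/2$. Their models are products of elliptic and hyperbolic Bishop quadrics and of a new quadric in $\cc^4$, said to be of complex type. They obtained the local hull when all factors are elliptic and the singularity is abelian, and this is also the case reported in their survey~\cite{GS26}. As far as we know, it has not been decided whether the quadric of complex type itself is polynomially convex.

In this paper we find the analogue of the elliptic--hyperbolic alternative for all these models. It does not follow the division into types, and it is not algebraic.

\subsection{Basic invariants}
We use coordinates $(z,w)\in\cc^p\times\cc^p$ and consider a real analytic germ
\[
M\colon\ w=E(z,\ov z),\qquad E=O(|z|^2).
\]
A \emph{product quadric} is a product of quadrics of the following two kinds, called its \emph{components}:
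\begin{gather}
w_1=(\ov z_1+az_1)^2,\qquad a\geq0,\quad a\neq1;\label{bishop}\\
w_1=(\ov z_2-cz_1)^2,\quad w_2=(\ov z_1-\ov cz_2)^2,\qquad c\in\cc,\quad c^2\neq1.\label{cx}
\end{gather}
The first is the Bishop quadric with $\gamma=1/(2a)$. The second is the quadric of \emph{complex type}; the parameter $\gamma_s$ of \cite{GS14} satisfies $4c^2\gamma_s(1-\gamma_s)=1$. Thus a product quadric has the form $w_j=L_j(z)^2$, $1\leq j\leq p$, where $L$ is a real linear automorphism of $\cc^p$. Adding holomorphic quadratic forms in $z$ to $w$, we obtain the \emph{flat forms}
\begin{gather}
w_1=z_1^2+2a|z_1|^2+\ov z_1^2;\label{bishopflat}\\
w_1=q(z_1,\ov z_2):=z_1^2-2cz_1\ov z_2+\ov z_2^2,\qquad w_2=\ov w_1.\label{cxflat}
\end{gather}
We call $M$ a \emph{higher order perturbation} of a quadric $Q$ if $Q$ is defined by the quadratic part of $E$.

For a higher order perturbation of a product quadric, the map $\pi_1(z,z')=(z,E(z,z'))$ is a branched covering of degree $2^p$ at $0\in\cc^{2p}$. The standing hypothesis of \cite{GS14} is the following.

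\medskip
\noindent\textbf{Condition D.} \emph{The covering $\pi_1$ has $2^p$ deck transformations.}
\medskip

Under this condition, let $\tau_1$ be the deck transformation with the smallest fixed point set, and let $\tau_2$ be its conjugate by $(z,z')\mapsto(\ov{z'},\ov z)$. The Moser--Webster map is $\sigma=\tau_1\tau_2$. Its eigenvalues are $\mu^{\pm1}$ for \eqref{bishop} and $\mu^{\pm1},\ov\mu^{\pm1}$ for \eqref{cx}, where $\mu+\mu^{-1}$ equals $4a^2-2$ and $4c^2-2$ respectively. The number
\[
|\Log(-\mu)|=\min\{|s|\colon e^s=-\mu\}
\]
is the same for all eigenvalues of a component.

\begin{defn}
A component is \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $|\Log(-\mu)|$ is less than, equal to or greater than $\pi$.
\end{defn}

If $\mu=|\mu|e^{i\theta}$ with $0\leq\theta<2\pi$, then subcritical means
\[
(\log|\mu|)^2<\theta(2\pi-\theta).
\]
Elliptic components are supercritical and hyperbolic ones are subcritical, while the excluded parabolic value $\mu=1$ lies on the critical curve. All three cases occur for the complex type. For instance, the critical negative values are $\mu=-e^{\pm\pi}$.

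\subsection{The dichotomy}
Our main result is the following.

\begin{thm}\label{main}
Let $M\subset\cc^{2p}$ be a real analytic higher order perturbation of a product quadric $Q$.
\begin{itemize}
\item[(i)] Suppose that all components of $Q$ are subcritical, and that either $M$ satisfies condition D or $p=2$. Then the origin has a compact neighborhood in $M$ which is polynomially convex and on which every continuous function is a uniform limit of holomorphic polynomials.
\item[(ii)] Suppose that some component of $Q$ is supercritical. Then there is a continuous family of analytic discs, attached to $M$ and not contained in $M$, which shrinks to the origin. In particular, no neighborhood of the origin in $M$ has its hull of holomorphy contained in $M$.
\end{itemize}
Assertion {\rm(ii)}, and assertion {\rm(i)} for $p=2$, remain true if the quadratic part of $M$ is only assumed to be sufficiently close to $Q$.
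\end{thm}

No non-resonance, small divisor or abelian condition is needed. Condition D cannot be omitted in (i) when $p=3$ (Example~\ref{needD}). At a critical component, both alternatives occur with the same quadratic part (Example~\ref{critex}).

For a component of complex type, the discs in (ii) are not Bishop discs of nearby elliptic points. Indeed, in $\cc^4$ all nearby complex tangents other than the origin are hyperbolic (Remark~\ref{nohyp}). The theorem also shows that polynomial convexity of a quadric in $\cc^4$ is not a semialgebraic condition on its coefficients (Remark~\ref{nonalg}).

\subsection{The hull of the quadric of complex type}
Write $c=\cosh\ell$ with $r=\RE\ell\geq0$, so that $\mu=e^{2\ell}$. The hull of \eqref{cxflat} is the union of the hulls of its fibers $\{w=\text{const}\}$. Each fiber with $w\neq0$ is the image, under a map $(z_1,z_2)\mapsto(\kappa z_1,\ov\kappa z_2)$, of the cylinder
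\[
\Sigma=\{q(z_1,\ov z_2)=1-c^2\}=\bigl\{\bigl(\cosh t,\ov{\cosh(t-\ell)}\bigr)\colon t\in\cc\bigr\}.
\]
Let $\Sigma_0$ be the part of $\Sigma$ where $0\leq\RE t\leq r$.

Suppose that $r>0$. Let $\wp$ be the Weierstrass function with periods $2\pi i$ and $2\ell$, composed with an affine map so that
\[
\wp(0)=\infty,\quad\wp(\pi i)=1,\quad\wp(\ell)=0,\quad\text{and put}\quad m=\wp(\ell+\pi i).
\]
Define meromorphic functions $P_1,P_2$ on $\cc$ by
\[
P_1(\cosh t)=\wp(t)=P_2(\cosh(t-\ell)).
\]
Let $\mathcal E=\{\cosh t\colon|\RE t|<r\}$, the interior of an ellipse, and let $[\cdot,\cdot]$ be the chordal distance on the Riemann sphere $\pp$. In section~\ref{secfiber} we prove the following.

\begin{thm}\label{fiber}
Let $r>0$ and $\mu\notin(0,\infty)$. Let $K$ be a compact set with $\Sigma_0\subset K\subset\Sigma$, and let $\wh K$ be its polynomial hull.
\begin{itemize}
\item[(i)] In the subcritical case $\wh K=K$.
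\item[(ii)] In the critical case $\wh K\setminus K$ is a single analytic disc.
\item[(iii)] In the supercritical case $\wh K$ is the union of $K$ and the set of $z\in\mathcal E\times\mathcal E$ for which $x=P_1(z_1)$ and $y=P_2(\ov z_2)$ satisfy
\begin{equation}\label{ineq}
\max_{a\in\{1,\infty\}}\frac{[x,a]}{[y,a]}\leq\min_{b\in\{0,m\}}\frac{[x,b]}{[y,b]}.
\end{equation}
This set has interior points in $\cc^2$, and $\wh K\setminus K$ is a union of analytic discs attached to $\Sigma_0$.
\end{itemize}
\end{thm}

The discs correspond to the round circles in $\pp$ that separate two arcs, namely the images under $\wp$ of the boundary curves of $\Sigma_0$. The critical curve arises from the boundary of a fundamental domain of the modular function.

\subsection{Hulls of higher order perturbations}
A higher order perturbation of a product quadric satisfying condition D is called \emph{abelian} in \cite{GS14} if certain $p$ maps $\sigma_j$, each composed of two of its involutions, commute. We use this notion only through the convergent normal form of \cite{GS14}, which is recalled in section~\ref{secabel}.

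\begin{thm}\label{abelintro}
Let $M$ have an abelian CR singularity with distinct eigenvalues and with no hyperbolic or critical component. Then the polynomial hull and the hull of holomorphy of a small compact neighborhood of the origin in $M$ have the same germ at the origin. This germ is fibered by products of filled ellipses, of conics, and of copies of the sets in Theorem~\ref{fiber}\,{\rm(iii)}. Its dimension is $2p+e_*+2s_+$, where $e_*$ counts the elliptic components and $s_+$ the supercritical components of complex type.
\end{thm}

Theorem~\ref{abel} gives the precise statement, and includes the polynomial hull in the critical case. For a supercritical abelian singularity of complex type in $\cc^4$, the hull therefore has dimension $6$. In general it is larger.

\begin{thm}\label{interior}
Let $Q\subset\cc^4$ be a supercritical quadric of complex type. There is a non-zero real quadratic form $\Delta$ on the space of cubic terms with the following property. If $M$ is a real analytic higher order perturbation of $Q$ whose cubic terms satisfy $\Delta\neq0$, then the hull of holomorphy of every neighborhood of the origin in $M$ has interior points in $\cc^4$. Some of these $M$ satisfy condition D.
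\end{thm}

Two cases are not settled here: quadrics that are not close to a product, and critical components at singularities that are not covered by Theorem~\ref{abel}.

Let us indicate the origin of the methods. Lifting $M$ to a union of totally real manifolds is the device of \cite{FS91}, where two sheets occur; compare Weinstock~\cite{We88}. Stability of polynomial convexity under $C^1$ perturbations was studied by L\o w--Wold~\cite{LW09} for totally real manifolds and by Gorai~\cite{Go19} for pairwise transverse unions. Our $2^p$ sheets are not pairwise transverse. We treat them in section~\ref{secmax} with S\l odkowski's local maximum sets~\cite{Sl86} and a rescaling in the manner of Brody~\cite{Br78}. The perturbation of discs in section~\ref{secdisc} follows the scheme of Forstneri\v c~\cite{Fo87} and Globevnik~\cite{Gl94}. Non-trivial hulls for other surfaces parametrized by a holomorphic and an anti-holomorphic function were found by O'Farrell and Sanabria-Garc\'ia~\cite{OS02}.

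\subsection{Notation}
For a compact set $K\subset\cc^n$, we write $P(K)$ for the closure of the polynomials in $C(K)$. The hull of holomorphy $\mathcal H(K)$ is the intersection of the pseudoconvex open sets containing $K$, so $\mathcal H(K)\subset\wh K$. Each $x\in\wh K$ has a \emph{representing measure}, that is, a probability measure $\nu$ on $K$ with $f(x)=\int f\,d\nu$ for all polynomials $f$.

Suppose that $K\subset\cc^k\times V$, where $V$ is a totally real subspace. Then all continuous functions of the second variable belong to $P(K)$, so a representing measure is carried by one fiber. Hence $\wh K$ is the union of the hulls of the fibers. We refer to this as the \emph{fiber principle}.

\section{Hulls of the fibers of a quadric of complex type}\label{secfiber}

We proceed in three steps. We first reduce the problem to the annulus $\Sigma_0$. We then show that $\wh\Sigma_0$ is swept out by discs associated with circles. Finally, we decide when such circles exist.

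Write $\ell=r+i\vartheta$. Let $g$ be the Green function of $[-1,1]$, so that $g(\cosh u)=|\RE u|$. The function $G(z)=g(z_1)+g(z_2)$ is plurisubharmonic. At the point of $\Sigma$ with parameter $t$ it equals $|\RE t|+|\RE t-r|$. Thus $G=r$ on $\Sigma_0$ and $G>r$ on $\Sigma\setminus\Sigma_0$.

\subsection{Reduction to an annulus}

\begin{lemma}\label{reduce}
Let $r\geq0$ and $\mu\notin(0,\infty)$.
\begin{itemize}
\item[(i)] If $K\subset\Sigma$ is compact, then $\wh K=K\cup\wh{K\cap\Sigma_0}$.
\item[(ii)] Every compact subset of $\{q(z_1,\ov z_2)=0\}$ is polynomially convex.
\end{itemize}
\end{lemma}

\begin{proof}
The hypothesis says that the two rays $e^{\pm i\vartheta}(0,\infty)$ are distinct.

(i) Let $J(\alpha,\beta)=\frac12(\alpha+\alpha^{-1},\beta+\beta^{-1})$ and $K'=J^{-1}(K)$. Let $z\in\wh K$, and write $z=J(\alpha_0,\beta_0)$ with $|\alpha_0|,|\beta_0|\geq1$. If $f$ is a Laurent polynomial with $|f|\leq1$ on $K'$, then $f^k$ satisfies a monic quartic equation whose coefficients are polynomials on $\cc^2$, bounded by $6$ on $K$. Letting $k\to\infty$ gives $|f(\alpha_0,\beta_0)|\leq1$. Hence $(\alpha_0,\beta_0)$ has a representing measure $\nu$ on $K'$ for Laurent polynomials.

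The points of $J^{-1}(\Sigma)$ are $(e^{\pm t},e^{\pm(\ov t-\ov\ell)})$. If the two signs agree, then $\alpha\beta=e^{\pm(2\RE t-\ov\ell)}$. Otherwise $|\alpha\beta|=e^{\pm r}$. Therefore each of the four monomials $W=\alpha^{\pm1}\beta^{\pm1}$ maps $K'$ into a compact set $Y$ formed by the closed disc of radius $e^r$ and two radial segments. The complement of $Y$ is connected. So $W(\alpha_0,\beta_0)\in Y$, and by Mergelyan's theorem
\begin{equation}\label{merg}
\int f(W)\,d\nu=f(W(\alpha_0,\beta_0))
\end{equation}
for every $f\in C(Y)$ that vanishes on the disc.

If $G(z)\leq r$, the four values $W(\alpha_0,\beta_0)$ lie in the disc. By \eqref{merg}, $|W|\leq e^r$ on the support of $\nu$ for all four monomials. Thus $J_*\nu$ is carried by $K\cap\{G\leq r\}=K\cap\Sigma_0$, and $z$ is in the hull of this set.

If $G(z)>r$, then $|\alpha_0\beta_0|>e^r$, and \eqref{merg} gives $\alpha\beta=\alpha_0\beta_0$ on the support of $\nu$. This determines the signs and $\RE t$. So $|\alpha|$ is constant on the support. Since $\nu$ reproduces both $\alpha$ and $\alpha^{-1}$, this constant is $|\alpha_0|$, and then $\alpha=\alpha_0$ on the support. Hence $z\in K$.

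(ii) On this set $\ov z_2=e^{\pm\ell}z_1$ and $z_1z_2=e^{\pm\ov\ell}|z_1|^2$. As above, a representing measure for a point $z^0$ is carried by the level set $z_1z_2=z_1^0z_2^0$. This is the origin, or a circle on which $|z_1|=\rho_1$ and $|z_2|=\rho_2$. In the second case $|z_j^0|\leq\rho_j$ and $|z_1^0z_2^0|=\rho_1\rho_2$, so $|z^0_j|=\rho_j$. In both cases the measure is a point mass.
\end{proof}

\subsection{Discs associated with circles}
In this subsection and the next we assume that $r>0$, and we allow $\mu>0$. The sets
\[
J_1=\wp(i\rr),\qquad J_2=\wp(\ell+i\rr)
\]
are disjoint arcs in $\pp$, with endpoints $1,\infty$ and $0,m$ respectively. Since $\wp(t)=\wp(t')$ exactly when $t'\equiv\pm t$ modulo the periods, $P_1$ maps $\mathcal E$ conformally onto $\pp\setminus J_2$, and $P_2$ maps $\mathcal E$ conformally onto $\pp\setminus J_1$. Let $f_1,f_2$ be the inverse maps. For $0<\RE t<r$ we have
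\begin{equation}\label{param}
f_1(\wp(t))=\cosh t,\qquad f_2(\wp(t))=\cosh(t-\ell).
\end{equation}

Let $D\subset\pp$ be an open round disc. We write $x\mapsto x^*$ for the reflection in $\pd D$, and $D^*$ for the complementary open disc.

\begin{defn}
The disc $D$ is \emph{separating} if $J_1\subset\ov D$ and $J_2\subset\ov{D^*}$. It is \emph{strictly separating} if $J_1\subset D$ and $J_2\subset D^*$.
\end{defn}

A separating disc gives a holomorphic embedding
\[
A_D\colon D\to\cc^2,\qquad A_D(x)=\bigl(f_1(x),\ov{f_2(x^*)}\bigr).
\]
Its image does not meet $\Sigma$, because $P_1(z_1)=P_2(\ov z_2)$ on $\Sigma$.

The map $A_D$ extends continuously to $\ov D$, with boundary in $\Sigma_0$. Away from the arcs this is \eqref{param}. Let $x_0\in\pd D\cap J_2$. Then $f_2$ is holomorphic near $x_0$. For $x\in D$ near $x_0$, write $x=\wp(t)$ with $0<\RE t<r$. The cluster set of $t$ modulo $2\pi i$ as $x\to x_0$ is finite and connected, so $t$ has a limit, and \eqref{param} applies again. The case $x_0\in J_1$ is the same, with $x^*$ in place of $x$.

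\begin{prop}\label{circles}
The set $\wh\Sigma_0\setminus\Sigma_0$ is the union of the discs $A_D(D)$ over all separating discs $D$.
\end{prop}

\begin{proof}
The discs lie in $\wh\Sigma_0\setminus\Sigma_0$ by what precedes. Conversely, let $z\in\wh\Sigma_0\setminus\Sigma_0$. Then $z\in\ov{\mathcal E}\times\ov{\mathcal E}$. If $z_j\in\pd\mathcal E$, the strict convexity of $\mathcal E$ shows that a representing measure for $z$ is carried by the points of $\Sigma_0$ with $j$th coordinate $z_j$. There is only one such point, contrary to $z\notin\Sigma_0$. Hence $z\in\mathcal E\times\mathcal E$. Put $x=P_1(z_1)\notin J_2$ and $y=P_2(\ov z_2)\notin J_1$. By \eqref{param}, $x\neq y$.

Fix $a\in J_1$ and $b\in J_2$, and let $\varphi$ be a M\"obius map with $\varphi(a)=0$ and $\varphi(b)=\infty$. The meromorphic functions
\[
F_1(s)=\varphi(P_1(s)),\qquad F_2(s)=1\big/\,\ov{\varphi(P_2(\ov s))}
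\]
have no poles in $\mathcal E$. The product $F(s_1,s_2)=F_1(s_1)F_2(s_2)$ has modulus one on $\Sigma_0$ outside a finite set. Let $R_j$ be the monic polynomial whose zeros are the poles of $F_j$ on $\pd\mathcal E$, with multiplicity, and let $R=R_1(s_1)R_2(s_2)$. Let $R_\e$ be obtained by moving each zero a distance $\e$ along the outer normal. By convexity, $|R|\leq|R_\e|$ on $\ov{\mathcal E}\times\ov{\mathcal E}$.

The function $RF/R_\e$ is holomorphic near this compact convex set, hence a uniform limit of polynomials on it. Its modulus is at most $1$ on $\Sigma_0$, and therefore at $z$. Letting $\e\to0$, we get $|F(z)|\leq1$, that is, $|\varphi(x)|\leq|\varphi(y)|$.

Choose a M\"obius coordinate on $\pp$ in which $x=0$ and $y=\infty$. The last inequality becomes $|a|\leq|b|$, and it holds for all $a\in J_1$ and $b\in J_2$. So the disc $D$ with center $0$ and radius $\max_{a\in J_1}|a|$ is separating. We have $x^*=y$, and thus $z=A_D(x)$.
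\end{proof}

\subsection{Existence of separating discs}
Put $\omega=i\ell/\pi$, so that the period lattice is proportional to $\zz+\omega\zz$. Since $\mu=e^{-2\pi i\omega}$, we have
\[
|\Log(-\mu)|=2\pi\min_{k\in\zz}|\omega-k-\tfrac12|.
\]
The supercritical values of $\omega$ therefore form the connected open set
\[
\mathcal D=\{\IM\omega>0\colon|\omega-k-\tfrac12|>\tfrac12\ \text{for all }k\in\zz\},
\]
and the critical values form its boundary $\pd\mathcal D$ in the upper half-plane.

The number $m=m(\omega)$ is the classical modular function. It has period $2$ and satisfies $m(-\ov\omega)=\ov{m(\omega)}$. It maps $\mathcal D\cap\{0<\RE\omega<1\}$ conformally onto the upper half-plane, sending the vertices $0,1,\infty$ to $1,\infty,0$; see \cite[Chapter 7, \S3.4--3.5]{Ah79}. Consequently
\begin{equation}\label{modular}
m(\omega)\notin[1,\infty)\ \text{ for }\omega\in\mathcal D,\qquad m(\omega)\in(1,\infty)\ \text{ for }\omega\in\pd\mathcal D.
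\end{equation}

\begin{prop}\label{exist}
\begin{itemize}
\item[(i)] In the supercritical case there are strictly separating discs. A disc is separating if and only if
\begin{equation}\label{ends}
\{1,\infty\}\subset\ov D,\qquad\{0,m\}\subset\ov{D^*},
\end{equation}
and it is then a limit of strictly separating discs.
\item[(ii)] In the critical case there is exactly one separating disc.
\item[(iii)] In the subcritical case there is none.
\end{itemize}
\end{prop}

\begin{proof}
Write $D^*=\{H<0\}$ with $H(\zeta)=a_0|\zeta|^2+\RE(a_1\zeta)+a_2$. Then \eqref{ends} reads
\begin{equation}\label{lin}
a_0\geq0,\quad H(1)\geq0,\quad H(0)\leq0,\quad H(m)\leq0.
\end{equation}
The corresponding strict inequalities have a solution if and only if the segment $[0,m]$ omits $1$, that is, $m\notin[1,\infty)$. Their solutions then form a convex set, which is dense in the set of solutions of \eqref{lin}.

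(i) Let $\mathcal G$ be the set of pairs $(\omega,D)$ with $\omega\in\mathcal D$ for which the strict inequalities hold. By \eqref{modular} and convexity, $\mathcal G$ is connected. Let $\mathcal G'\subset\mathcal G$ be the open subset where $D$ is strictly separating. It suffices to show that $\mathcal G'=\mathcal G$.

As $r\to\infty$, we have $m\to0$ and $\wp(i\theta)\to1/\sin^2(\theta/2)$ uniformly in the chordal metric, while $\wp(\ell+t)=m/\wp(t)$. So $J_1$ tends to $[1,\infty]$ and $J_2$ to $\{0\}$. Thus $\mathcal G'$ is not empty.

Let $(\omega,D)\in\mathcal G$ be in the closure of $\mathcal G'$. Then $D$ is separating. Define a continuous function $h$ on $\pp$ by $h(\wp(t))=\RE t$ for $0\leq\RE t\leq r$. Then $g\circ f_1=h$ and $g\circ f_2=r-h$. The maximum principle gives $G\circ A_D\leq r$, which means
\begin{equation}\label{refl}
h(x)\leq h(x^*),\qquad x\in\ov D.
\end{equation}
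Suppose that there is a point $x_0\in\pd D\cap J_1$. It is not an endpoint of $J_1$. So near $x_0$ we have $h=|v|$, where $v$ is the real part of a local inverse of $\wp$. As $v$ has no zero in $D^*$, we may take it positive there. By \eqref{refl}, the harmonic function $v(x)+v(x^*)$ is non-negative on $\ov D$ near $x_0$, and by symmetry in a full neighborhood of $x_0$. It vanishes at $x_0$, hence identically. Therefore $J_1$ and $\pd D$ coincide near $x_0$. By analytic continuation $\wp(i\rr)\subset\pd D$, which is impossible because the endpoints of $J_1$ lie in $D$.

The same argument, with $J_2,r-h,D^*$ in place of $J_1,h,D$, shows that $\pd D$ misses $J_2$. So $\mathcal G'$ is closed in $\mathcal G$, and (i) follows.

(ii) Take $\omega_k\in\mathcal D$ tending to $\omega$, with strictly separating discs $D_k$. The chordal diameters of $D_k$ and $D_k^*$ are bounded below. So a subsequence converges to a separating disc. Since $m>1$ and $H$ is convex, \eqref{lin} forces $H$ to vanish on $\rr$. Thus a separating disc is the upper or the lower half-plane. If both were separating, $J_1$ and $J_2$ would be disjoint arcs of $\rr\cup\{\infty\}$ with interlaced endpoints, which is impossible.

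(iii) Suppose that a separating disc exists. We show that $\omega\in\ov{\mathcal D}$. Choose a M\"obius coordinate in which it is the unit disc. For $0<s\leq1$, the arcs $sJ_1$ and $s^{-1}J_2$ are disjoint. The double covers of $\pp$ branched at their four endpoints form a continuous family of tori $\cc/(\zz+\omega_s\zz)$, marked by continuity from $\omega_1=\omega$. The preimage of $sJ_1$ represents the period $1$, and $m(\omega_s)$ is the cross ratio of the four endpoints.

For $s<1$ the unit circle strictly separates the two pairs of endpoints. So $m(\omega_s)\notin[1,\infty)$, and $\omega_s\notin\pd\mathcal D$ by \eqref{modular}. Moreover, the annulus $s<|\zeta|<1/s$ lifts to an annulus in the torus whose core represents the period $1$. The length--area inequality gives $\IM\omega_s\geq\pi^{-1}\log(1/s)$. Hence $\omega_s\in\mathcal D$ for small $s$, and therefore for all $s<1$. So $\omega\in\ov{\mathcal D}$.
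\end{proof}

\begin{proof}[Proof of Theorem~\ref{fiber}]
By Lemma~\ref{reduce}, $\wh K=K\cup\wh\Sigma_0$. Parts (i) and (ii) follow from Propositions~\ref{circles} and~\ref{exist}.

For (iii), let $z\in\mathcal E\times\mathcal E$. If $x=y$, then $z\in\Sigma_0$. If $x\neq y$, the discs $D$ with $x\in D$ and $x^*=y$ are the sublevel sets of $[x,\cdot]/[y,\cdot]$. One of them satisfies \eqref{ends} exactly when \eqref{ineq} holds. The inequality is strict at the points of $A_D(D)$ for a strictly separating $D$, so these are interior points.
\end{proof}

\begin{cor}\label{model}
If all components of a product quadric $Q$ are subcritical, then the hull of every compact subset of $Q$ lies in $Q$.
\end{cor}

\begin{proof}
It suffices to treat one component, in flat form, and to apply the fiber principle. For a hyperbolic component the fibers are hyperbolas or a pair of lines in $\cc$, and their compact subsets have connected complement. For a component of complex type we have $\mu\notin(0,\infty)$. We use Lemma~\ref{reduce} and the equality $\wh\Sigma_0=\Sigma_0$. The latter holds by Theorem~\ref{fiber} if $r>0$, and because $\Sigma_0\subset\rr^2$ if $r=0$.
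\end{proof}

\section{Local maximum sets and unions of totally real subspaces}\label{secmax}

The fibration used above is destroyed by a general perturbation. In this section we isolate a strong form of polynomial convexity which passes to products and survives Lipschitz perturbations.

\subsection{Local maximum sets}

\begin{defn}
A polynomial $P$ \emph{peaks} on $X$ at $x\in X$ if $\RE P(z)\leq\RE P(x)-|z-x|^2$ for all $z\in X$ near $x$. A relatively closed subset $X$ of an open set $\Omega\subset\cc^n$ is a \emph{local maximum set} in $\Omega$ if no polynomial peaks on $X$ at any point.
\end{defn}

The following facts are standard~\cite{Sl86}. We include the short arguments.

\begin{lemma}\label{lms}
\begin{itemize}
\item[(i)] A relatively closed set $X\subset\Omega$ is a local maximum set if and only if, for every compact $B\subset\Omega$ meeting $X$ and every continuous plurisubharmonic $\psi$ near $B$, the maximum of $\psi$ on $X\cap B$ is attained on $\pd B$. If $S$ is closed, a bounded local maximum set $X$ in $\cc^n\setminus S$ lies in the hull of $\ov X\cap S$.
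\item[(ii)] If $K$ is compact, then $\wh K\setminus K$ is a local maximum set in $\cc^n\setminus K$.
\item[(iii)] Let $X_k$ be local maximum sets in $\Omega_k$, and suppose that each compact subset of $\Omega$ lies in $\Omega_k$ for large $k$. Then the limit set $\Omega\cap\bigcap_N\ov{\bigcup_{k\geq N}X_k}$ is a local maximum set in $\Omega$.
\item[(iv)] Preimages of local maximum sets under biholomorphisms, and under the map $(u,t)\mapsto(u^2,t)$ of $\cc\times\cc^{n-1}$, are local maximum sets.
\item[(v)] A local maximum set cannot lie, near one of its points, in a totally real $C^1$ manifold or in a finite union of totally real subspaces.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If the maximum is not attained on $\pd B$, smooth $\psi$ and add $\e|z|^2$. The result is strictly plurisubharmonic and has a local maximum on $X$. A multiple of its Levi polynomial peaks there. The converse is clear. The last assertion follows in the same way, with $\psi=\RE P$ on $\ov X$.

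(ii) This is Rossi's local maximum modulus principle~\cite{Ro60}.

(iii) A polynomial that peaks on the limit set would violate (i) for some $X_k$ on a small ball.

(iv) Invariance under biholomorphisms follows from (i). If $P$ peaks on the preimage at a point with $u=0$, then $\max_\pm\RE P(\pm\sqrt w,t)$ violates (i).

(v) Suppose that the manifold is tangent at $x$ to a subspace of $\rr^n$. Then $-2\sum(z_j-x_j)^2$ peaks at $x$. For a union of subspaces, choose a nearby point of the set that lies in the fewest of them. Near that point the set lies in one subspace.
\end{proof}

\subsection{Stable configurations}
A \emph{configuration} is a finite union $S=\bigcup V_i$ of totally real linear subspaces of dimension $n$ in $\cc^n$. For $v\in S$, let $S_v$ be the union of those $V_i$ that contain $v$. Thus $S_0=S$, the sets $S$ and $S_v$ agree near $v$, and $(S_v)_{v'}=S_{v+\e v'}$ for small $\e>0$.

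\begin{defn}
A configuration $S$ has the \emph{Liouville property} if $\dist(\cdot,S)$ is unbounded on every non-empty local maximum set in $\cc^n\setminus S$. It is \emph{stable} if $S_v$ has the Liouville property for all $v\in S$.
\end{defn}

The configuration $\rr^n$ is stable. Indeed, if $|\IM z|$ were bounded on such a set, the strictly plurisubharmonic function $|\IM z|^2-\e|z|^2$ would attain a positive maximum on it for small $\e$.

\begin{lemma}\label{product}
A product of stable configurations is stable.
\end{lemma}

\begin{proof}
Since $(S\times S')_{(v,v')}=S_v\times S'_{v'}$, it suffices to treat the Liouville property. Let $X$ be a local maximum set in the complement of $S\times S'\subset\cc^n\times\cc^{n'}$, at bounded distance from $S\times S'$. Let $Y$ be the closure of the projection of $X$ to $\cc^n$, with $S$ removed. The sets $\{(z,t/k)\colon(z,t)\in X\}$ have a limit set $X'$ in $(\cc^n\setminus S)\times\cc^{n'}$. It is a local maximum set, and
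\[
Y\times\{0\}\subset X'\subset Y\times S'.
\]
Suppose that a polynomial $P$ peaks on $Y$ at $y$. The fiber of $X'$ over $y$ is a non-empty closed subset of $S'$. By Lemma~\ref{lms}\,(v), some polynomial $P'$ peaks on this fiber, say at $t_0$. For large $N$, the function $\RE(NP(z)+P'(t))$ violates Lemma~\ref{lms}\,(i) for $X'$ on a small product of balls centered at $(y,t_0)$.

Hence $Y$ is a local maximum set in $\cc^n\setminus S$. It is at bounded distance from $S$, so it is empty. By symmetry $X\subset S\times S'$, and so $X$ is empty.
\end{proof}

The next proposition says that a local maximum set cannot stay close to a perturbed stable configuration.

\begin{prop}\label{thick}
Let $S\subset\cc^n$ be stable. There is $\delta>0$ with the following property. Let $\Phi\colon\cc^n\to\cc^n$ be a map such that $\Phi-I$ is $\delta$-Lipschitz. Let $X$ be a local maximum set in $B(x,\rho)\setminus\Phi(S)$ that contains the center $x$ of the ball. Then $X$ contains a point at distance greater than $\delta\rho$ from $\Phi(S)$.
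\end{prop}

\begin{proof}
Suppose that $\Phi_k,X_k,x_k$ give a counterexample with $\delta=k^{-2}$, for each $k\geq3$. After a dilation we may take $\rho=1$. Put $d_k=\dist(\cdot,\Phi_k(S))$, so that $0<d_k\leq k^{-2}$ on $X_k$.

Start at $y=x_k$. As long as there is $y'\in X_k$ with $|y'-y|\leq kd_k(y)$ and $d_k(y')>2d_k(y)$, replace $y$ by $y'$. The process stops at a point $y_k$, and summing a geometric series gives $|y_k-x_k|\leq1/k$. Put $\rho_k=d_k(y_k)$. Then $B(y_k,k\rho_k)\subset B(x_k,1)$, and $d_k\leq2\rho_k$ on $X_k\cap B(y_k,k\rho_k)$.

We rescale by $z\mapsto(z-y_k)/\rho_k$. The set $\Phi_k(S)$ becomes $\Psi_k(S-b_k)$, where
\[
b_k=\Phi_k^{-1}(y_k)/\rho_k,\qquad\Psi_k(z)=\bigl(\Phi_k(\rho_k(b_k+z))-y_k\bigr)/\rho_k.
\]
Here $\Psi_k(0)=0$ and $\Psi_k-I$ is $k^{-2}$-Lipschitz. Pass to a subsequence such that $\dist(b_k,V_i)$ is bounded for $i$ in a set $\mathcal I$ and tends to infinity for the other $i$. The set $\mathcal I$ is not empty, because $\dist(b_k,S)\leq2$. By linear algebra, $b_k$ stays at bounded distance from $V=\bigcap_{i\in\mathcal I}V_i$. So we may assume that $b_k=v_k+a_k$ with $v_k\in V$ and $a_k\to a$. For large $k$, we have $v_k\in V_i$ exactly when $i\in\mathcal I$. Let $v$ be one such $v_k$.

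The distance functions to $\Psi_k(S-b_k)$ now converge locally uniformly to the distance function to $S_v-a$. By Lemma~\ref{lms}\,(iii), the rescaled sets $X_k\cap B(y_k,k\rho_k)$ have as limit set a local maximum set in the complement of $S_v-a$. It contains the origin, which is at distance $1$ from $S_v-a$, and all its points are at distance at most $2$. This contradicts the Liouville property of $S_v$.
\end{proof}

\begin{cor}\label{cone}
Let $S$ be a configuration that contains the hull of each of its compact subsets. If $S_v$ has the Liouville property for all $v\neq0$, then $S$ is stable.
\end{cor}

\begin{proof}
Note that $S_v$ is stable for $v\neq0$. Let $X$ be a non-empty local maximum set in $\cc^n\setminus S$ at bounded distance from $S$. By Lemma~\ref{lms}\,(i), $X$ is unbounded. Choose $x_k\in X$ with $|x_k|\to\infty$ and $x_k/|x_k|\to v\in S$. On balls of a small fixed radius centered at $x_k/|x_k|$, the sets $X/|x_k|$ contradict Proposition~\ref{thick} for $S_v$ and $\Phi=I$.
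\end{proof}

\section{Polynomial convexity in the subcritical case}\label{secconvex}

In this section $Q\colon w_j=L_j(z)^2$ is a product quadric whose components are all subcritical. Its preimage under $F(z,u)=(z,u_1^2,\dots,u_p^2)$ is the configuration
\[
S=\{(z,u)\colon u_j=\pm L_j(z),\ 1\leq j\leq p\},
\]
which consists of $2^p$ subspaces.

\begin{lemma}\label{stable}
The configuration $S$ is stable.
\end{lemma}

\begin{proof}
By Lemma~\ref{product} we may assume that $Q$ has one component. By Corollaries~\ref{model} and~\ref{cone}, it suffices to consider $S_v$ with $v\neq0$. For a hyperbolic component $S_v$ is a single subspace, so this case is settled.

For the complex type, $L_1=\ov z_2-cz_1$ and $L_2=\ov z_1-\ov cz_2$ do not both vanish at $v$. If neither vanishes, $S_v$ is a single subspace. Suppose, say, that $L_1$ vanishes. Then $S_v=\{u_1=\pm L_1,\ u_2=\e L_2\}$ with a fixed sign $\e$. Put $t=\e u_2+\ov cz_2$ and $s=z_2-\ov ct$. In the linear coordinates $(z_1,t,s,u_1)$ we have
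\[
S_v=\{t=\ov z_1\}\times\{u_1=\pm\ov s\}.
\]
The second factor comes from the hyperbolic quadric with $a=0$. So $S_v$ is stable by Lemma~\ref{product}.
\end{proof}

For approximation we use a theorem of O'Farrell, Preskenis and Walsh~\cite{OPW84}; see also \cite[\S6.3]{St07}. It implies that $P(K)=C(K)$ if $K$ is polynomially convex and has a closed subset $K'$ such that $P(K')=C(K')$ and $K\setminus K'$ is locally contained in totally real $C^1$ manifolds.

\begin{lemma}\label{approx}
Let $K$ be polynomially convex. Let $K=K_0\supset K_1\supset\dots\supset K_N=\emptyset$ be closed sets such that each $K_j\setminus K_{j+1}$ is locally contained in totally real $C^1$ manifolds. Then $P(K)=C(K)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lms}\,(ii) and (v), each $K_j$ is polynomially convex. Apply the quoted theorem by descending induction on $j$.
\end{proof}

\subsection{Submanifolds with the maximum number of deck transformations}
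Here analyticity is needed only to reach the form \eqref{square} below.

\begin{prop}\label{lip}
There is $\delta>0$ with the following property. If $B\subset\cc^p$ is a closed ball and $R\colon B\to\cc^p$ is a $\delta$-Lipschitz map of class $C^1$, then
\begin{equation}\label{square}
K=\{(z,w)\colon z\in B,\ w_j=(L_j(z)+R_j(z))^2,\ 1\leq j\leq p\}
\end{equation}
is polynomially convex, and $P(K)=C(K)$.
\end{prop}

\begin{proof}
Extend $R$ to $\cc^p$ by composing it with the nearest point projection onto $B$. Let $\Phi$ be the inverse of $(z,u)\mapsto(z+L^{-1}R(z),u)$. The Lipschitz constant of $\Phi-I$ is $O(\delta)$, and
\[
K':=F^{-1}(K)=\Phi(S)\cap(B\times\cc^p).
\]
So $\wh{K'}\setminus K'$ is a bounded local maximum set in the complement of $\Phi(S)$. Proposition~\ref{thick}, with $\rho$ large, shows that it is empty.

Let $K'_j$ be the subset of $K'$ where at least $j$ of the coordinates $u_i$ vanish. Locally, $K'_j\setminus K'_{j+1}$ lies in one of the $2^p$ totally real sheets $u_i=\pm(L_i+R_i)$. By Lemma~\ref{approx}, $P(K')=C(K')$. Averaging over the sign changes of $u$ gives $P(K)=C(K)$, which implies that $K$ is polynomially convex.
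\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(i)} under condition D]
By \cite[Lemma 2.8 and Proposition 2.10]{GS14}, a submanifold satisfying condition D is holomorphically equivalent to one of the form $w_j=B_j(z,\ov z)^2$, with $B_j$ real analytic and $B_j(0)=0$.

The quadratic parts of equivalent submanifolds differ by linear changes of $z$ and $w$ and by holomorphic terms. We make the linear change of $z$ and compare the determinants $\det\pd_{\ov z}E$ of the two quadratic parts. This shows that the product of the linear parts of the $B_j$ is a non-zero multiple of $\prod L_j$, as a polynomial in $z,\ov z$. After permuting and scaling the $w_j$, we therefore have $B_j=L_j+O(|z|^2)$.

Proposition~\ref{lip} now applies on a small ball. For small $K$, the property $P(K)=C(K)$ does not depend on the holomorphic coordinates.
\end{proof}

\subsection{Arbitrary perturbations in $\cc^4$}
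Let $p=2$ and $E_Q=(L_1^2,L_2^2)$. Let $\mathcal B_\delta$ be the set of holomorphic maps $E(z,z')$ on $\{|z|<3,\ |z'|<3\}$ that vanish to second order at $0$ and satisfy $\sup|E-E_Q|<\delta$. By the Schwarz lemma, $\mathcal B_\delta$ is preserved by the rescalings
\begin{equation}\label{rescale}
E\mapsto E^\e=\e^{-2}E(\e\,\cdot),\qquad0<\e\leq1.
\end{equation}
These correspond to the dilations $(z,w)\mapsto(z/\e,w/\e^2)$. The assertions of Theorem~\ref{main}\,(i) for $p=2$ therefore follow from the next proposition.

\begin{prop}\label{c4}
If $\delta$ is small and $E\in\mathcal B_\delta$, then $K(E)=\{w=E(z,\ov z),\ |z|\leq1\}$ is polynomially convex, and $P(K(E))=C(K(E))$.
\end{prop}

\begin{proof}
Suppose that $E_k\to E_Q$ and that $X_k=\wh{K(E_k)}\setminus K(E_k)$ is not empty. Let $\e_k=\sup_{X_k}|z|$. By Lemma~\ref{lms}\,(i), $X_k$ lies in the hull of $K(E_k)\cap\{|z|\leq\e_k\}$. In particular $\e_k>0$, and by \eqref{rescale} we may assume that $\e_k=1$.

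The set $K(E_Q)$ is polynomially convex, so $X_k$ lies in any given neighborhood of it for large $k$. Thus, along a subsequence, points of $X_k$ converge to a point $(z^0,w^0)\in Q$ with $|z^0|=1$. Near this point $X_k$ is a local maximum set in the complement of the graph $M_k$ of $E_k$. We may assume that $L_2(z^0)\neq0$.

Suppose first that $L_1(z^0)\neq0$. Then $Q$ is totally real at $(z^0,w^0)$. On a small fixed ball, and for large $k$, the manifold $M_k$ is the image of the tangent space of $Q$ under a map $\Phi_k$ as in Proposition~\ref{thick}. Since $\dist(\cdot,M_k)\to0$ uniformly on $X_k$, we have a contradiction.

Suppose now that $L_1(z^0)=0$. Use $z$ and $s_j=L_j(z,z')$ as holomorphic coordinates near $(z^0,\ov{z^0})$. We can solve $w_2=E_{k,2}$ for $s_2$. Then $E_{k,1}$ becomes a holomorphic function of $(z,w_2,s_1)$ that tends to $s_1^2$. By the Morse lemma with parameters,
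\[
E_{k,1}=\beta_k(z,E_{k,2})+B_k^2
\]
on a fixed neighborhood, where $\beta_k$ and $B_k$ are holomorphic, $\beta_k\to0$ and $B_k\to L_1$.

Let $F_k(z,u,w_2)=(z,u^2+\beta_k(z,w_2),w_2)$. Near $(z^0,0,w_2^0)$ we have
\[
M_k':=F_k^{-1}(M_k)=\{u=\pm B_k(z,\ov z),\ w_2=E_{k,2}(z,\ov z)\}.
\]
By Lemma~\ref{lms}\,(iv), $F_k^{-1}(X_k)$ is a local maximum set in the complement of $M_k'$ there. It contains points tending to $(z^0,0,w_2^0)$, and $\dist(\cdot,M'_k)$ tends to $0$ uniformly on it. Define $\psi_k(z)\in\cc^2$ by
\[
L_1(\psi_k(z))=B_k(z,\ov z),\qquad2L_2(z^0)L_2(\psi_k(z))=E_{k,2}(z,\ov z)-w_2^0.
\]
The $\psi_k$ converge in $C^1$ to a map whose differential at $z^0$ is the identity. So on a small fixed ball, and for large $k$, the Lipschitz constant of $\psi_k-I$ is as small as we wish. We extend $\psi_k-I$ to $\cc^2$ with the same constant. The map $(z,u,w_2)\mapsto(\psi_k(z),u,w_2-w_2^0)$ sends $M_k'$ locally onto
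\[
\{u=\pm L_1(z),\ w_2=2L_2(z^0)L_2(z)\}.
\]
This configuration is linearly equivalent to some $S_v$, so it is stable. Again Proposition~\ref{thick} gives a contradiction. Hence $K(E)$ is polynomially convex for small $\delta$.

The complex tangents of the graph of $E$ are the zeros of $C=\det\pd_{\ov z}E$, which is close to $\pm4L_1L_2$. At a zero with $|z|=1$, one of the $L_j$ is small, say $L_1$, and the other is bounded below. Nearby, the complex tangents lie in the manifold $\{w_1=E_1+C,\ w_2=E_2\}$, which is totally real there. By \eqref{rescale}, the set of complex tangents is locally contained in totally real manifolds on $0<|z|\leq1$. We apply Lemma~\ref{approx}, with $K_1$ the set of complex tangents and $K_2=\{0\}$.
\end{proof}

\begin{exmp}\label{needD}
Let $L_j=\ov z_j+a_jz_j$ with distinct $a_j\in(0,1)$, and consider
\[
M\colon\quad w_1=L_1^2+z_3^2\ov z_2,\quad w_2=L_2^2+z_3^2\ov z_1,\quad w_3=L_3^2.
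\]
All three components are hyperbolic. The points where $2L_1=2L_2=z_3^2\neq0$ accumulate at the origin. At such a point $\pd_{\ov z}E$ has rank two, its kernel is spanned by $(1,-1,0)$, and its image is annihilated by $w_1-w_2$. The quadratic part of $E_1-E_2$ along the line $z+\zeta(1,-1,0)$ is $2(a_1-a_2)|\zeta|^2+(a_1^2-a_2^2)\zeta^2$. So these points are elliptic, with Bishop invariant $0$. By \cite{Bi65}, $M$ is not locally polynomially convex at the origin.
\end{exmp}

\section{Attached discs in the supercritical case}\label{secdisc}

We show that the discs of section~\ref{secfiber} survive arbitrary perturbations. We then examine their first order displacement. The quadric $Q\colon w=E_Q$ is now taken in flat form.

\subsection{Persistence of discs}
Let $\mathcal A$ be the Banach space of holomorphic functions on the unit disc that are of class $C^{1/2}$ up to the boundary. By Privalov's theorem, every $f\in C^{1/2}(S^1)$ can be written as $h_1+\ov h_2$, with $h_1,h_2\in\mathcal A$ depending real linearly and boundedly on $f$.

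\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(ii)}]
We first define a disc $(Z,W)$ attached to $Q$, with $W$ constant. Fix a supercritical component. If it is of complex type, take a strictly separating disc $D$ and identify it with the unit disc by a M\"obius map. Put $(Z_1,Z_2)=A_D$ and $W_1=\ov W_2=1-c^2$. If it is elliptic, put $W_1=1$, and let $Z_1$ be a Riemann map onto the interior of the ellipse given by \eqref{bishopflat}. In both cases these $Z_j$ are holomorphic near the closed disc, and their derivatives have no zeros. In each other component take a constant disc at a totally real point.

We claim that the derivative at $(Z,W)$ of the map
\[
\mathcal A^{2p}\to C^{1/2}(S^1)^p,\qquad(z,w)\mapsto w-E_Q(z,\ov z),
\]
has a bounded real linear right inverse. This is checked in each component. For a constant disc it follows from the invertibility of $\pd_{\ov z}E_Q$.

For the complex type, let $b_1,b_2$ be the partial derivatives of $q$ at $(Z_1,\ov Z_2)$. They have no common zero on $S^1$. Differentiating $q(Z_1,\ov Z_2)=1-c^2$ along $|\zeta|=1$, we get
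\[
b:=b_1\zeta Z_1'=b_2\ov{\zeta Z_2'},
\]
so $b$ has no zeros. Put $\dot z_j=\zeta Z_j'h_j$. The linearized equations, with right-hand sides $g_1,g_2$, are equivalent to
\[
\dot w_1-\ov{\dot w_2}=g_1-\ov g_2,\qquad h_1+\ov h_2=(\dot w_1-g_1)/b.
\]
They are solved in this order. For the elliptic type, $b=\zeta Z_1'\,\pd_{z_1}E_Q$ is real and has no zeros, for the same reason. The equation is $\dot w_1-2b\RE h_1=g_1$. Its imaginary part is solved for $\dot w_1$, and then its real part for $h_1$. This proves the claim. It also shows that $Q$ is totally real along the boundary of the disc.

We regard $E$ as a parameter in the Banach space of bounded holomorphic maps on a large ball of $\cc^{2p}$. The map $(E,z,w)\mapsto w-E(z,\ov z)$ is smooth. By the implicit function theorem, for $E$ near $E_Q$ there is a disc near $(Z,W)$ that is attached to the graph of $E$ and depends smoothly on $E$.

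Suppose that the quadratic part of $M$ is close to $E_Q$. Then this applies to the maps $E^\e$ of \eqref{rescale} for all small $\e\geq0$, where $E^0$ is the quadratic part. We obtain discs $(Z^\e,W^\e)$, and the discs $(\e Z^\e,\e^2W^\e)$ are attached to $M$ and shrink to the origin. For $\e>0$ they are not constant, and $M$ is totally real along their boundaries. So they are not contained in $M$. By the continuity principle, the hull of holomorphy of a neighborhood of $0$ in $M$ contains these discs for all small $\e$.
\end{proof}

\begin{rem}\label{nohyp}
Consider \eqref{cx} at a point where $L_1=0\neq L_2$. The complex tangent projects to the $z_2$ direction, and the quadratic part of $w_1$ along it is $\ov\zeta^2$. So the Bishop invariant is $\infty$. The same holds where $L_2=0\neq L_1$. By \eqref{rescale}, all complex tangents of a higher order perturbation of \eqref{cx} in a small punctured neighborhood of $0$ are hyperbolic.
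\end{rem}

\begin{rem}\label{nonalg}
By Corollary~\ref{model} and Propositions~\ref{circles} and~\ref{exist}, the quadric \eqref{cx} is locally polynomially convex exactly when $|\Log(-\mu)|<\pi$. This condition is not semialgebraic. Otherwise a polynomial $P\neq0$ would satisfy $P(-e^s,-e^{\pi^2/s})=0$ for $|s|=\pi$, and so for all $s\neq0$. Replacing $s$ by $s+2\pi ik$, $k\in\zz$, shows that $P=0$.
\end{rem}

\subsection{Hulls with interior points}

\begin{proof}[Proof of Theorem~\ref{interior}]
Keep the disc $(Z_1,Z_2)=A_D$, parametrized so that both coordinates of $z^0=Z(0)$ are non-zero. Put $v^0=1-c^2$. Concentric circles of radius $\rho$ near $1$ give the discs
\begin{equation}\label{pencil}
\zeta\mapsto(Z_1(\rho\zeta),Z_2(\zeta/\rho)),
\end{equation}
all attached to $\Sigma$ and centered at $z^0$. We can also move the pair of symmetric points $0,\infty$ by M\"obius maps, and apply the maps $(\kappa z_1,\ov\kappa z_2)$. This embeds \eqref{pencil} in a smooth family of discs attached to $Q$, indexed by $(z,v,\rho)$ near $(z^0,v^0,1)$, with centers $(z,v,\ov v)$. By the implicit function theorem, as above, this family deforms smoothly into discs attached to the graph of $E^\e$. Let $\Gamma_\e(z,v,\rho)$ be their centers. By the continuity principle, these centers lie in the hull of holomorphy of the part of that graph over a fixed ball.

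Let $e(z,\ov z)$ be the cubic part of $E_1-\ov E_2$. On the graph of $E^\e$ we have $w_1-\ov w_2=\e e+O(\e^2)$, and $w_1-\ov w_2$ is harmonic on each disc. So its value at $\Gamma_\e(z^0,v^0,\rho)$ is $\e n(\rho)+O(\e^2)$, where $n(\rho)$ is the mean of $e$ over the boundary of \eqref{pencil}.

For $e=\alpha z_1^2\ov z_1+\beta z_2^2\ov z_2$, the function $n$ is a Laurent series in $\rho^2$. The coefficients of $\rho^2$ and $\rho^{-2}$ are $2\alpha Z_1(0)|Z_1'(0)|^2$ and $2\beta Z_2(0)|Z_2'(0)|^2$. Choose $\alpha,\beta$ so that they equal $1$ and $i$. Then the curve $n$ does not lie in a real line. Hence there is $\rho_0$ near $1$ such that the quadratic form
\[
\Delta(e)=\IM\bigl(\ov{n'(\rho_0)}\,n''(\rho_0)\bigr)
\]
does not vanish at this $e$. A submanifold \eqref{square} with quadratic $R$ satisfies condition D, and in the flat coordinates it has $e=2L_1R_1-2\ov L_2\ov R_2$. Since $L_1,\ov L_2$ span the same space as $z_1,\ov z_2$, the chosen $e$ is of this form.

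Now suppose that $\Delta(e)\neq0$. The maps
\[
(z,v,\rho)\mapsto\e^{-1}\bigl(\Gamma_\e(z^0+\e z,v^0+\e v,\rho)-(z^0,v^0,\ov{v^0})\bigr)
\]
are smooth up to $\e=0$. At $\e=0$, and for $\rho$ in a small interval $T$ around $\rho_0$, we get a parametrization of the hypersurface $\{w_1-\ov w_2\in n(T)\}$. This is the product of $\cc^2$ and a tube over a curve of non-zero curvature, so its Levi form is not zero. For small $\e>0$, the centers $\Gamma_\e$ therefore contain a real hypersurface with non-zero Levi form. Small discs attached to such a hypersurface shrink to its points and fill an open set. By the continuity principle this open set lies in the hull of holomorphy. Undoing the dilation completes the proof.
\end{proof}

\section{Hulls at an abelian CR singularity}\label{secabel}

Let $M$ have an abelian CR singularity with distinct eigenvalues and no hyperbolic component. We index the elliptic components by $e$, and those of complex type by pairs $s,s'$. By \cite[Theorem 9.3 and the proof of Theorem 9.5]{GS14}, there are holomorphic coordinates $(z,\zeta)$ in which $M$ is parametrized by
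\begin{gather}
z_j=\xi_j+\Lambda_j(\zeta)\eta_j,\qquad\zeta_j=\xi_j\eta_j,\qquad1\leq j\leq p,\label{nf}\\
\eta_e=\ov\xi_e,\qquad\xi_{s'}=\ov\xi_s,\qquad\eta_{s'}=\ov\eta_s.\nonumber
\end{gather}
(We use $\zeta_j$ as a coordinate in place of $\Lambda_j(\zeta)\zeta_j$.) The $\Lambda_j$ are holomorphic, and the $\Lambda_j(0)^2$ are eigenvalues of $\sigma$. On the totally real space $V=\{\zeta_e\in\rr,\ \zeta_{s'}=\ov\zeta_s\}$, near $0$, we have $\Lambda_e>1$, $\Lambda_{s'}=1/\ov\Lambda_s$, $|\Lambda_s|>1$ and $\Lambda_s^2\notin\rr$.

The fiber of $M$ over $\zeta\in V$, with all $\zeta_e\geq0$, is a product. Its factor of index $e$ is an ellipse or a point. Let $H_e(\zeta)$ be the convex hull of this factor. For a factor of complex type we have
\[
z_s=\xi_s+\Lambda_s\eta_s,\qquad\ov z_{s'}=\xi_s+\Lambda_s^{-1}\eta_s.
\]
Write $\Lambda_s(\zeta)=e^\ell$. If $\zeta_s=0$, the factor lies in the pair of planes $\ov z_{s'}=z_s$ and $\ov z_{s'}=e^{-2\ell}z_s$. Let $H_s(\zeta)$ be this pair, which is linearly equivalent to $\{q=0\}$. If $\zeta_s\neq0$, put $\kappa^2=4\zeta_se^\ell$ and $2\xi_s=\kappa e^{-t}$. Then
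\[
z_s=\kappa\cosh t,\qquad\ov z_{s'}=\kappa e^{-\ell}\cosh(t-\ell).
\]
So the factor lies in $N(\Sigma)$, where $N(z_1,z_2)=(\kappa z_1,\ov{\kappa e^{-\ell}}z_2)$ and $\Sigma$ is the cylinder with parameter $\ell$. We put $H_s(\zeta)=N(\Sigma\cup\wh\Sigma_0)$. This set is given by Theorem~\ref{fiber} with $\mu=\Lambda_s(\zeta)^2$.

\begin{thm}\label{abel}
Let $K$ be a small compact neighborhood of the origin in the submanifold \eqref{nf}. The germ of $\wh K$ at the origin is that of
\[
H=\Bigl\{(z,\zeta)\colon\zeta\in V,\ \zeta_e\geq0,\ z\in\prod_eH_e(\zeta)\times\prod_sH_s(\zeta)\Bigr\}.
\]
If no component is critical, the same is true of $\mathcal H(K)$.
\end{thm}

\begin{proof}
Both hulls increase with $K$. So it suffices to treat the neighborhoods $K=\{|\xi_j|,|\eta_j|\leq\e,\ |\zeta_j|\leq\e^3\}$ for small $\e$. The fibers of such a set are products. Their factors contain the whole ellipses and the whole annuli $N(\Sigma_0)$, since $|\xi_j|+|\eta_j|=O(\e^{3/2})$ on these. The hull of a product is the product of the hulls. The first assertion now follows from the fiber principle and Lemma~\ref{reduce}.

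Suppose that no component is critical. Then, for small $\zeta$, each $\Lambda_s(\zeta)^2$ lies on the same side of the critical curve as $\Lambda_s(0)^2$. In the supercritical range, $\wh\Sigma_0$ depends continuously on $\ell$ in the Hausdorff metric. Indeed, polynomial hulls are always upper semicontinuous. Lower semicontinuity holds because strictly separating discs persist and are dense among the separating ones.

Let $(z,\zeta)\in\wh K$. For $0\leq t\leq1$ we define a compact product set $K_t\subset K$ in the fiber over $t\zeta$. In an elliptic factor we take the ellipse. In a factor of complex type where $(z_s,z_{s'})$ is not on the fiber of $M$, we take the annulus $N(\Sigma_0)$ over $t\zeta$; such a factor is supercritical. In the remaining factors $(z_s,z_{s'})$ has parameters $(\xi_s,\eta_s)$, and we take the point with parameters $\sqrt t\,(\xi_s,\eta_s)$. Then $\wh K_t$ is continuous in $t$, $\wh K_0=\{0\}$, and $(z,\zeta)\in\wh K_1$.

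Let $\Omega\neq\cc^{2p}$ be a pseudoconvex open set containing $K$. If $\wh K_t\subset\Omega$, then Lemma~\ref{lms}\,(i) and (ii), applied to $-\log\dist(\cdot,\pd\Omega)$, give $\dist(\wh K_t,\pd\Omega)\geq\dist(K,\pd\Omega)$. So the set of such $t$ is open and closed in $[0,1]$, and it contains $0$. Hence $(z,\zeta)\in\Omega$, and $\mathcal H(K)=\wh K$.
\end{proof}

An elliptic component contributes $3$ to the dimension of $H$. A component of complex type contributes $4$ if it is subcritical and $6$ if it is supercritical. This proves Theorem~\ref{abelintro}.

\begin{exmp}\label{critex}
Let $p=2$, and let $e^{2\ell}$ be critical and not real, with $\RE\ell>0$. Consider \eqref{nf} with one component of complex type and
\[
\Lambda_1=\exp(\ell+b\zeta_1\zeta_2),\qquad\Lambda_2=\exp(-\ov\ell-b\zeta_1\zeta_2),\qquad b\in\rr.
\]
These submanifolds satisfy condition D and have the same quadratic part. On $V$ we have $\zeta_1\zeta_2=|\zeta_1|^2$. So the fibers over small $\zeta\neq0$ are subcritical, critical or supercritical according as $b<0$, $b=0$ or $b>0$. By Theorem~\ref{abel}, $M$ is locally polynomially convex if $b<0$. If $b=0$, its local hull is obtained by adding one disc over each $\zeta\neq0$. If $b>0$, the local hull has dimension $6$.
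\end{exmp}

\end{document}
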